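# Separable Linear Programs Below the $m^{1/2+2\alpha}$ Barrier

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dong, Goranci, Li, Sachdeva and Ye solve linear programs with $m$ variables and an $n^\alpha$-separable constraint graph to high accuracy in $\tilde O(m+m^{1/2+2\alpha})$ time. They describe this bound as a natural barrier for interior point methods. We improve it to $m^{\delta}(m+m^{5\alpha/2})$ for every fixed $\delta>0$. The exponent for planar programs drops from $3/2$ to $5/4$, and the almost-linear range grows from $\alpha\le 1/4$ to $\alpha\le 2/5$. We also improve the bounds for programs of small treewidth and for planar multicommodity flow.

## 1. Introduction

Consider the linear program
$$\min\{c^\top x: Ax=b,\ l\le x\le u\},\qquad A\in\mathbb R^{n\times m},\ n\le m.$$
Let $R=\|u-l\|_2$, and suppose some feasible $x$ satisfies $l+r\le x\le u-r$. To *solve* the program is to find, with high probability, a feasible point whose cost is within $\varepsilon\|c\|_2R$ of the optimum, where $\varepsilon\le 1/2$. Put $\Lambda=\log(R/(r\varepsilon))$.

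Time counts operations on real numbers, including square roots and Gaussian samples. We make no claim about bit complexity.

The *dual graph* of $A$ has the rows as vertices and the column supports as hyperedges. It is *$n^\alpha$-separable* if every subgraph on $k$ vertices has a balanced vertex separator of size $O(k^\alpha)$.

### Previous results

The best bound I know for separable programs is $\tilde O((m+m^{1/2+2\alpha})\Lambda)$ [DGLSY, Theorem 1.1]. The same paper solves planar $k$-commodity flow in $\tilde O(k^{5/2}n^{3/2})$ time.

For treewidth $\tau$, Dong, Lee and Ye [DLY] obtained $\tilde O(m\tau^2\Lambda)$, and Gu and Song [GS] obtained $\tilde O(m\tau^{(\omega+1)/2}\Lambda)$.

The recent bounds $\omega\le 9/4$ [OAI] and $\omega(1,\frac12,1)=2$ [Uzn, Corollary 1.2] make the last exponent $13/8$. They also make the general solver of Cohen, Lee and Song [CLS] run in $m^{9/4+o(1)}\Lambda$ time. They do not affect $m^{1/2+2\alpha}$, which is the cost of $\sqrt m$ matrix–vector products with the top separator matrix.

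### New results

**Theorem 1.** Fix $\alpha<1$ and $\delta>0$. Suppose the dual graph is $n^\alpha$-separable, with separators computable in time $T(n)$. Then the program can be solved in time
$$O\big(m^{\delta}(m+m^{5\alpha/2})\Lambda\big)+\tilde O(T(n)).$$

**Theorem 2.** Fix $\delta>0$.

(a) Given a tree decomposition of the dual graph with width $\tau\ge1$ and $O(m)$ bags, the program can be solved in time $O(m^{1+\delta}\tau^{3/2}\Lambda)$.

(b) Consider a feasible minimum-cost $k$-commodity flow instance on a simple planar graph with $n$ vertices and integer data bounded by $U$. In time $O(k^{5/2+\delta}n^{5/4+\delta}\log(U/\varepsilon))$ one can find flows that obey the capacities, violate the demands by at most $\varepsilon$ in total, and cost at most $\mathrm{OPT}+\varepsilon$.

The table omits logarithms and the factor $m^\delta$.

| Class | Previous | This paper |
|---|---|---|
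| $n^\alpha$-separable | $m+m^{1/2+2\alpha}$ | $m+m^{5\alpha/2}$ |
| planar | $m^{3/2}$ | $m^{5/4}$ |
| $\alpha=1/3$ | $m^{7/6}$ | $m$ |
| treewidth $\tau$ | $m\tau^{13/8}$ | $m\tau^{3/2}$ |
| planar $k$-commodity flow | $k^{5/2}n^{3/2}$ | $k^{5/2}n^{5/4}$ |

Theorem 1 improves the exponent of [DGLSY] for all $1/4<\alpha<1$. It also beats the general solver for $\alpha<9/10$. It does not reach the time $m+m^{\alpha\omega}$ of one nested dissection solve [LRT], which remains open.

Both theorems follow from one statement. Call $\gamma\in[5/2,3]$ *admissible* if matrix products with dimensions $n,n,\lceil\sqrt n\rceil$, in any order, take $O(n^{\gamma-1/2})$ time. Every $\gamma>5/2$ is admissible by [Uzn]. The older bound $\omega(1,\frac12,1)<2.043$ [WXXZ] allows $\gamma=2.543$, which already gives $m^{1.272}$ for planar programs.

For admissible $\gamma$, multiplication, inversion and Cholesky factorization take $O(n^\gamma)$ time. A column basis of an $n\times N$ matrix with $n=O(N)$ takes $O(Nn^{\gamma-1})$ time [BH, IMH].

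A *hierarchy* is a binary tree of depth $O(\log m)$ whose leaves are the columns of $A$. We identify a node with its set of columns. For a leaf $i$, let $\partial i$ be the support of column $i$. For an internal node $H$, let $\partial H$ be the set of rows with nonzeros both inside and outside $H$. If $H$ has children $C_1,C_2$, put $N_H=1+|\partial C_1\cup\partial C_2|$. The *cost* of the hierarchy is
$$\mathcal W=\sum_{H\text{ internal}}N_H\min(N_H,|H|)^{\gamma-1}.$$

**Theorem 3.** Fix an admissible $\gamma$ and $\delta>0$. Given a hierarchy of cost $\mathcal W$, the program can be solved in time $O(m^\delta\,\mathcal W\Lambda)$.

### Method

Earlier algorithms touch the top separator in each of $\sqrt m$ iterations. In ours, every tree node runs on its own clock. In the planar case, a separator of size $N$ is touched about $\sqrt N$ times on average, at cost about $N^2$ each time.

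Each node reports an approximate Schur complement to its parent. Each node also injects auxiliary potentials on its boundary. These give extra barrier weight to the variables that influence its Schur complement, so large Schur complements move slowly.

The weights depend on the reports, and the reports depend on the weights. The main step, Lemma 8, shows that this feedback is dissipative. Each node can therefore steer its report using only its own error.

Several ingredients come from earlier work:

- Leverage-score weights are due to Vaidya [Vai] and Lee and Sidford [LS].
- Soft-max potentials with low-rank maintenance follow [CLS].
- Schur complements on separator trees follow [LRT, DGG+, DGLSY].
- The energy identity in Lemma 8 is Tellegen's theorem from circuit theory.
- Equation (5) is a Robin transmission condition, as in P.-L. Lions's domain decomposition method.

## 2. Reduction to one phase

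### 2.1 Theorem 3 implies Theorems 1 and 2

Take $\gamma$ close enough to $5/2$. It suffices to construct hierarchies.

*Separable graphs.* Suppose the columns of $H$ touch $k_H$ rows. If $k_H$ exceeds a large constant, find a balanced separator $S_H$ of this subgraph. Split the columns so that each row outside $S_H$ is touched by only one child. Otherwise split $H$ by any balanced binary tree. These bottom trees cost $O(m)$ in total. Separability forces single columns to have $O(1)$ nonzeros.

Above the bottom trees, $k_H$ decreases geometrically along each path, and
$$k_{C_1}+k_{C_2}\le k_H\big(1+O(k_H^{\alpha-1})\big).$$
The product of these factors along a path is $O(1)$. Thus at each depth $\sum k_H=O(n)$, and so $\sum|S_H|^\gamma=O(n+n^{\alpha\gamma})$.

Also $|\partial C_1|+|\partial C_2|\le|\partial H|+2|S_H|+O(1)$. Applying Minkowski's inequality at each of the $O(\log n)$ depths gives $\sum_HN_H^\gamma=\tilde O(m+n^{\alpha\gamma})$. As in [DGLSY], finding the separators takes $\tilde O(T(n))$ time. This proves Theorem 1.

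*Treewidth.* Attach each column as a leaf to a bag containing its support, and duplicate bags to make all degrees at most three. Recursively cut an edge that leaves at most $2/3$ of the current columns on each side. A row of $\partial H$ lies in a bag at one of the $O(\log m)$ edges cut above $H$. Hence $N_H=O(\tau\log m)$, and
$$\mathcal W\le\sum_H N_H^{\gamma-1}|H|=\tilde O(m\tau^{\gamma-1}).$$

*Multicommodity flow.* Delete arcs of capacity zero and add capacity slacks. For each conservation constraint add two excess variables of opposite signs, with upper bound $\Theta(nU)$ and cost $\Theta(nU^2/\varepsilon)$. Splitting each capacity equally among its $k+1$ variables shows $r\ge1/(k+1)$. A solution with additive error $\varepsilon$ has the required properties.

Take the hierarchy above for the incidence matrix together with one unit column per vertex. Replace each leaf by a balanced tree on its $O(k)$ associated columns. Each such tree costs $O(k^\gamma)$, and each old $N_H$ grows by a factor $O(k)$. So $\mathcal W=\tilde O(k^\gamma n^{\gamma/2})$. ∎

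### 2.2 Tree representations

A *tree representation* of a subspace $V\subseteq\mathbb R^m$ consists of:

- a rooted tree with $O(m)$ nodes and leaves $1,\dots,m$;
- a dimension $q_C$ for each node, equal to $1$ at the leaves and $0$ at the root;
- for each internal $H$, a matrix $[J_H^\partial\ J_H^F]$ of full column rank, with $n_H=\sum_{C\text{ child of }H}q_C$ rows, where $J^\partial_H$ has $q_H$ columns.

We require that $V$ be the set of leaf values of the families $\zeta_C\in\mathbb R^{q_C}$ that satisfy
$$(\zeta_C)_{C\text{ child of }H}=J_H^\partial\zeta_H+J^F_H\xi_H\tag{1}$$
for some vectors $\xi_H$. Put $n_i=1$ at the leaves, so that always $q_C\le n_C$.

**Lemma 4.** Given a hierarchy, in $O(\mathcal W)$ time we can compute a representation of the row space of $A$ on the same tree, with $\sum_Cn_C^\gamma=O(\mathcal W)$. In the same time we can orthogonally project a point onto $\{Ax=b\}$.

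*Proof.* We construct matrices $T_C\in\mathbb R^{q_C\times\partial C}$ bottom-up. At a leaf, $T_i$ is the transposed column.

At $H$, stack the children's matrices as $[T^\partial\ T^F]$, with columns indexed by $\partial H$ and by $F_H=(\partial C_1\cup\partial C_2)\setminus\partial H$. Let $J^F$ be an orthonormal basis of the range of $T^F$. Extend it by $J^\partial$ to an orthonormal basis of the whole range, and set $T_H=J^{\partial\top}T^\partial$. Since $q_H\le\min(|H|,|\partial H|)$, we have $n_H\le2\min(N_H,|H|)$. This gives the size and time bounds.

For any $y$, the vectors $\zeta_C=T_Cy_{\partial C}$ satisfy (1) and have leaf values $A^\top y$.

Conversely, the sets $F_H$ partition the nonzero rows. Given $\xi$, choose $y_{F_H}$ top-down, linearly in $\xi$, so that $J^{F\top}(T^\partial y_{\partial H}+T^Fy_{F_H})=\xi_H$. Write $y=\mathcal Y\xi$. Then $\mathcal J=A^\top\mathcal Y$ sends $\xi$ to the leaf values in (1). By orthonormality, $\mathcal J$ is an isometry onto the row space. The projection of $x$ is therefore $x+\mathcal J\mathcal Y^\top(b-Ax)$. ∎

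Sections 3–5 prove the following.

**Proposition 5 (one phase).** Let $V$ have a tree representation of constant depth $L$, with at most $d$ children per node. Let $W\ge\sum_Cn_C^\gamma$ be a power of two that exceeds a constant depending on $L$. Let $x^0,s^0>0$ satisfy $W^{-2}\le x_i^0s_i^0\le W^2$ for all $i$.

In time $\tilde O(d^2W)$ we can find, with high probability, positive vectors $x\in x^0+V^\perp$ and $s\in s^0+V$ with
$$x_is_i\ge1\ \text{ for all }i,\qquad\langle x,s\rangle\le10W.$$

### 2.3 Proposition 5 implies Theorem 3

We use two programs in standard form, as in [LV]. In each, every column of $A$ is replaced by at most four columns, and one private row is added for it. This changes $\mathcal W$ by a constant factor.

Apply Lemma 4. Keep only the leaves and the nodes whose depth is a multiple of $\lceil\delta'\log_2m\rceil$, composing the injective maps (1) in between. The result has constant depth, $d\le2m^{\delta'}$ and $W=O(d^2\mathcal W)$, and takes $O(dW)$ time to build. We use the same $W$ for both programs and take $\delta'=\delta/5$.

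Call a feasible primal–dual pair *$\mu$-balanced* if all $x_is_i\ge\mu$ and $\langle x,s\rangle\le10W\mu$. By scaling, one phase turns any pair with products in $[W^{-2}\mu,W^2\mu]$ into a $\mu$-balanced pair. In particular it can halve $\mu$. The output is checkable, so a phase that fails or overruns its time bound is repeated.

The first program minimizes $\mathbf 1^\top(v^++v^-)$ over $x^\pm,v^\pm\ge0$ subject to
$$A(l+x^++v^+-v^-)=b,\qquad x^++x^-=u-l.$$
Let $x_\circ$ be the projection of $(l+u)/2$ onto $\{Ax=b\}$. Start with
$$x^\pm=(u-l)/2,\qquad v^-=2R\mathbf 1,\qquad v^+=v^-+x_\circ-(l+u)/2.$$
Take dual slacks $1$ on $v^\pm$ and $2R/(u_i-l_i)$ on $x_i^\pm$. All products lie in $[R,3R]$, so this pair is $R$-balanced.

There is a feasible point $x^*$ with $v^\pm=0$ and $x^\pm\ge r$. Every $\mu$-balanced pair satisfies
$$\mathbf 1^\top(v^++v^-)+\langle x^*,s\rangle=\langle x,s\rangle\le10W\mu.$$
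Hence $s_i^\pm\le10W\mu/r$ and $x_i^\pm\ge r/(10W)$. Halve $\mu$ until $|v^+-v^-|\le x^\pm/2$ coordinatewise. This holds once $\mu\le r/(200W^2)$.

The second program has no $v^\pm$ and has cost $(c,0)$. The point $x^\pm\pm(v^+-v^-)$ is strictly feasible for it. If $c=0$ we are done.

Otherwise take the dual slack $(c,0)+(2\|c\|_2R/\mu)(s^+,s^-)$. It is feasible because $(s^+,s^-)$ lies in the row space and $s_i^\pm\ge\mu/R$. The products lie in $\|c\|_2R\cdot[\frac12,45W]$. Run phases until the duality gap is at most $\varepsilon\|c\|_2R$.

The total number of phases is $O(\Lambda+\log W)$. ∎

## 3. The network

From now on, constants and the logarithmic exponents in $\tilde O$ may depend on $L$. The norm $\|\cdot\|$ is the Frobenius norm. For a family indexed by nodes, $\|g\|^2=\sum_C\|g_C\|^2$. In an expression such as $I+O(\eta)$, the error is in operator norm. Set
$$p=3\log_2W,\qquad\eta=p^{-2}.$$

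Multiply $s_i$ and divide $x_i$ by a common factor, rescaling the representation accordingly, so that $x^0=\frac p{p+2}s^0$. Then $W^{-1}\le s_i^0\le2W$.

A *port* is a node with $q_C\ge1$. At other nodes, matrices with $q_C$ rows are empty. Nodes with $n_H=0$ play no role. For a port put
$$\bar n_C=\max(n_C,n_{\mathrm{parent}(C)}),\qquad w_C=\bar n_C^{(\gamma-1)/2}.$$
Then
$$\sum_Cw_C^2q_C\le2W,\qquad\sum_C\bar n_C^\gamma\le(d+1)W.\tag{2}$$

### 3.1 Definition

A *state* consists of a scale $\beta>0$ and, at each port $C$:

- a *report* $\hat K_C=[h_C\ K_C]\in\mathbb R^{q_C\times(1+q_C)}$ with $\Sigma_C:=(K_C+K_C^\top)/2\succ0$;
- an amplitude $\beta_C\ge\beta w_C$;
- a square matrix $B_C$ with $B_CB_C^\top=\Sigma_C^{-1}$.

The state determines *potentials* $Z_C^\circ,Z_C,Z_C'$ and *currents* $Y_C^\circ,Y_C,Y_C'$. Each is a matrix with $q_C$ rows. It has one column numbered $0$, and one block of $q_{C'}$ columns for each port $C'$. Column $0$ carries the linear program. The algorithm never forms these matrices.

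Let $e^\top$ be the unit row vector of column $0$, and write $\hat Z=\binom{e^\top}{Z}$. Bold letters denote stacking over the children of a node, block-diagonally in the case of $\mathbf K$ and $\boldsymbol\Sigma$.

At each internal node $H$ we require, for some matrix $\Xi$,
$$\mathbf Z^\circ=J^\partial Z_H'+J^F\Xi,\qquad J^{F\top}\mathbf Y^\circ=0,\qquad Y_H'=J^{\partial\top}\mathbf Y^\circ.\tag{3}$$
At each port $C$ we require
$$Z=Z^\circ+(\beta_CB_C\text{ placed in block }C),\qquad Y^\circ=\hat K\hat Z^\circ,\qquad Y=\hat K\hat Z,\tag{4}$$
$$Y'+\Sigma Z'=Y+\Sigma Z.\tag{5}$$

Write $Z=(\zeta,z)$ and $Z'=(\zeta',z')$, separating column $0$ from the rest. At a leaf $i$ we require $s:=s_i^0+\zeta'>0$ and
$$Y'=\nabla f_i(Z'),\qquad f_i(\zeta',z')=x_i^0\zeta'+\frac{\|z'\|^{p+2}}{(p+2)s^p}.\tag{6}$$
With
$$\vartheta=\|z'\|/s,\qquad D=\vartheta^p,\qquad x=\tfrac p{p+2}\vartheta^{p+2}s,$$
equation (6) reads $Y'=(x_i^0-x,\ Dz')$.

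The Hessian of $f_i$ equals $D$ on the $z'$-directions orthogonal to $z'$. In the coordinates $(s,\|z'\|)$ it is
$$D\begin{pmatrix}\frac{p(p+1)}{p+2}\vartheta^2&-p\vartheta\\-p\vartheta&p+1\end{pmatrix},\qquad\text{with determinant }\tfrac p{p+2}D^2\vartheta^2.\tag{7}$$
So $f_i$ is convex. When $\vartheta=\Theta(1)$, its Hessian has eigenvalues between $\Omega(D/p)$ and $O(pD)$.

The *residual* at a port is
$$\rho=Y-Y'=\Sigma(Z'-Z).$$

**Solving the equations.** The equations have a unique solution, which is found top-down. At an internal node define
$$G=J^F(J^{F\top}\mathbf KJ^F)^{-1}J^{F\top},\qquad E=(I-G\mathbf K)J^\partial,$$
$$E^*=J^{\partial\top}(I-\mathbf KG),\qquad S=J^{\partial\top}\mathbf KE.$$
Then (3) is equivalent to
$$\mathbf Z^\circ=EZ_H'-G\mathbf he^\top,\qquad Y_H'=SZ_H'+E^*\mathbf he^\top.\tag{8}$$
The Schur complement $S=E^\top\mathbf KE$ has positive definite symmetric part. So (5) gives
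$$\rho=\Delta\hat Z,\qquad\Delta=\Sigma(S+\Sigma)^{-1}\big(\hat K-[E^*\mathbf h\ \ S]\big).\tag{9}$$
Substituting $Z'_H=Z_H+\Sigma^{-1}\Delta\hat Z_H$ into (8) gives $\hat Z_C^\circ=\mathcal E_C\hat Z_H$ for each child $C$. The matrix $\mathcal E_C$ depends only on the reports of $H$ and its children.

At a leaf, (5) and (6) say that $z'=2Kz/(K+D)$ and
$$\frac{2K\|z\|}{K+\vartheta^p}\Big(\frac K\vartheta-\frac p{p+2}\vartheta^{p+1}\Big)=Ks_i^0-x_i^0+h+2K\zeta.\tag{10}$$
Here $z\neq0$ by (4). The left side has negative derivative in $\vartheta$ and runs from $+\infty$ to $-\infty$. So there is a unique root, depending smoothly on the data.

Since $z'$ is parallel to $z$, again $\rho=\Delta\hat Z$ for a unique $1\times2$ matrix $\Delta$. It is a function of $\hat K$, $\zeta$ and $\|z\|$, and its second entry is $K(K-D)/(K+D)$.

By induction, $Z_C,Z_C',Y_C,Y_C'$ vanish outside column $0$ and the blocks of $C$ and its ancestors. The matrices $Z^\circ_C,Y^\circ_C$ also vanish in block $C$. Hence the *moment matrices* $M_C=\hat Z_C\hat Z_C^\top$ are positive definite and satisfy
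$$M_C=\mathcal E_CM_H\mathcal E_C^\top+\beta_C^2\,\mathrm{diag}(0,\Sigma_C^{-1}).\tag{11}$$
If $q_H=0$, then $M_H=1$.

**Normalized coordinates.** At any fixed instant we may change basis at every port by the constant maps
$$Z\mapsto B^{-1}Z,\qquad Y\mapsto B^\top Y,\qquad K\mapsto B^\top KB,$$
transforming the other data accordingly. This preserves the equations and makes $\Sigma=B=I$ at that instant. *All norms below are taken in these coordinates.* The numbers $\vartheta_i$, $D_i/K_i$ and $x_is_i$ keep their original meaning.

Put $\theta_C=\beta_C$ at internal ports and $\theta_i=\|z_i\|$ at leaves. By (4),
$$z_Cz_C^\top\succeq\theta_C^2I,\qquad\theta_C\ge\beta w_C.\tag{12}$$

Call the state *good* if $\|\rho_C\|_{\rm op}\le2\eta\theta_C$ at every port and $1/32\le\vartheta_i\le32$ at every leaf.

### 3.2 Good states

**Lemma 6.** In a good state, $K_C$ and $S_H$ are $I+O(\eta)$, and $D_i/K_i=1+O(\eta)$. The matrices $E,E^*,G$ have operator norm at most $1+O(\eta)$. Moreover,
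$$\zeta^\top\Sigma_H\zeta=(1+O(\eta))\min_\xi\,(J^\partial\zeta+J^F\xi)^\top\boldsymbol\Sigma\,(J^\partial\zeta+J^F\xi)\quad\text{for all }\zeta,\tag{13}$$
$$\sum_{\text{leaves }i}\theta_i^2\le(1+O(\eta))\sum_C\beta_C^2q_C.\tag{14}$$

*Proof.* Let $\Delta_1$ be $\Delta$ without its first column. By (12), $\|\Delta_1\|_{\rm op}\le2\eta$. This proves the claim at the leaves.

Proceed upward, assuming $\mathbf K=I+O(\eta)$. The matrices $G,E,E^*,S$ are unchanged if we change the basis $J^F$ or add combinations of its columns to $J^\partial$. So assume that $J^F$ is orthonormal and $J^{F\top}J^\partial=0$. Then $G=J^FJ^{F\top}+O(\eta)$, and
$$E=(I+O(\eta))J^\partial,\qquad E^*=J^{\partial\top}(I+O(\eta)),\qquad S=J^{\partial\top}(I+O(\eta))J^\partial.$$
Let $P=J^{\partial\top}J^\partial$, which is the matrix of the minimum in (13). By (9), $K-S=(S+I)\Delta_1$. Thus
$$\|K-P\|_{\rm op}=O(\eta)(1+\|P\|_{\rm op}).$$
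Taking symmetric parts gives the same bound for $I-P$, so $P=I+O(\eta)$. This proves everything except (14).

Outside column $0$, the maps $Z_H\mapsto Z_H'\mapsto\mathbf Z^\circ$ are $I+\Delta_1$ and $E$. Each port adds $\beta_C^2q_C$ to the squared norm. Since the depth is constant, (14) follows. ∎

**Lemma 7 (rounding).** From a good state we can compute, in $O(W)$ time, vectors $\check x\in x^0+V^\perp$ and $\check s\in s^0+V$ with
$$\check x_i=(1+O(\eta))x_i,\qquad\check s_i=(1+O(\eta))s_i,\qquad\check x_i\check s_i=(1+O(1/p))\theta_i^2.$$

*Proof.* Let $v$ be a vector indexed by the columns, with $v_0=1$ and with zeros in the leaf blocks. At an internal port,
$$(Z_C'-Z_C^\circ)v=\beta_Cv_C+\rho_Cv,\qquad(Y_C'-Y_C^\circ)v=\beta_CK_Cv_C-\rho_Cv.$$
The matrix $\rho_C$ involves only column $0$ and the blocks of $C$ and its ancestors, and $\|\rho_C\|_{\rm op}\le2\eta\beta_C$. So we can choose the blocks $v_C$ top-down, each of norm $O(\eta)$, to make the first expression vanish at every internal port. In the same way, choose $v'$ to make the second vanish.

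By (3), the vectors $Z_C^\circ v$ satisfy (1), so $(Z_i^\circ v)_i\in V$. Also by (3), any solution $\zeta$ of (1) satisfies
$$\sum_{C\text{ child of }H}\langle Y_C^\circ v',\zeta_C\rangle=\langle Y_H^\circ v',\zeta_H\rangle.$$
Telescoping to the root gives $(Y_i^\circ v')_i\in V^\perp$.

Set $\check s_i=s_i^0+Z_i^\circ v$ and $\check x_i=x_i^0-Y_i^\circ v'$. In normalized coordinates these differ from $s_i$ and $x_i$ by $O(\eta\theta_i)$. Both $s_i$ and $x_i$ are $\Theta(\theta_i)$, because $\vartheta_i=\Theta(1)$. Finally,
$$x_is_i=\tfrac p{p+2}(D_i/K_i)\|z_i'\|^2=(1+O(1/p))\theta_i^2.$$

To compute the result, propagate only the vectors $Z_C^\circ v$ and $Z_C^\circ v'$ through (8) and (9). This takes $O(n_H^\gamma)$ time at node $H$. Any factors $B_C$ may be used. ∎

## 4. Moving the state

We move the state in continuous time. The reports and amplitudes are piecewise linear. For the analysis, let $B$ evolve by
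$$\dot B=-\tfrac12\Sigma^{-1}\dot KB.$$
This preserves $BB^\top=\Sigma^{-1}$, since both sides solve the linear equation $\dot N=-\frac12(\Sigma^{-1}\dot KN+N\dot K^\top\Sigma^{-1})$.

### 4.1 The schedule

Put $\beta_C=\beta w_C$ at internal ports and $\beta_i=\beta w_i+\lambda a_i$ at leaves, with $a_i$ chosen below. Start from $\beta=W^{-2}$ and $\lambda=1$. There are three stages, each linear on unit time intervals:

1. Double $\beta$ in each unit of time until $\beta=2W$.
2. Lower $\lambda$ to $0$ in one unit of time.
3. Halve $\beta$ in each unit of time until $\beta=2$.

The total duration is $O(p)$.

At time $0$, set all $h_C=0$, set $K_i=1$ at the leaves, and set $K_H=S_H$ bottom-up. Also replace each $J_H^\partial$ by its current $E_H$. This replacement changes neither $V$ nor the network, and it gives $\|J_H^\partial\|_{\rm op}\le1$ at time $0$.

The internal residuals and all $\zeta_C$ now vanish, and each $E$ is an isometry. By (2),
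$$\|Z_i^\circ\|^2+\beta^2w_i^2\le2W\beta^2\le(s_i^0)^2.$$
So we can choose $a_i\in[0,s_i^0]$ such that $\|z_i\|=s_i^0$. Then $Z_i'=Z_i$ solves the leaf equations, with $\vartheta_i=1$. The initial state is therefore good, and all its residuals are zero. Using (11), it takes $O(dW)$ time to compute it together with all $M_C$.

Throughout the schedule, $|\dot\beta_C|\le\beta w_C$. Define
$$\phi_C=\beta w_C\sqrt{q_C},\qquad\text{so that}\qquad\|\phi\|^2\le2W\beta^2.$$

**A priori bounds.** Consider any good state on this schedule. We have $\sum\beta_C^2q_C=O(W^3)$. Since $\check x-x^0$ is orthogonal to $\check s-s^0$, Lemmas 6 and 7 give
$$\langle\check x,s^0\rangle+\langle x^0,\check s\rangle=\langle\check x,\check s\rangle+\langle x^0,s^0\rangle=O(W^3).$$
Thus, in the original coordinates, $x_i,s_i=O(W^4)$, while $x_is_i\ge W^{-4}/2$. It follows that $W^{-13}\le\vartheta_i^{p+2}\le W^{13}$. Using $K_i=(1+O(\eta))\vartheta_i^p$ and (13), we obtain
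$$\tfrac1{21}\le\vartheta_i\le21,\qquad W^{-14}\Sigma_C(0)\preceq\Sigma_C\preceq W^{14}\Sigma_C(0).\tag{15}$$

### 4.2 Dissipation

Define the *control* and the *speed* at a port by
$$g_C=\dot{\hat K}_C\hat Z_C,\qquad\nu_C=\phi_C+\|g_C\|+\|\dot Z_C\|+\|\dot Y_C\|+\|\dot Z_C'\|+\|\dot Y_C'\|.$$
By (12) and the definition of $\theta_C$,
$$\|\dot K_C\|\le\|g_C\|/\theta_C,\qquad|\dot\theta_C|\sqrt{q_C}=O(\nu_C).\tag{16}$$
Write $C\sim H$ if $C$ is a port that equals $H$ or is a child of $H$.

**Lemma 8.** In a good state, for arbitrary velocities of the reports:

(a) $\|\nu\|=O(\|g\|+\|\phi\|)$.

(b) For internal $H$ and each child $C$, we have $\|\dot\Delta_H\hat Z_H\|+\|\dot{\mathcal E}_C\hat Z_H\|=O\big(\sum_{C'\sim H}\|g_{C'}\|\big)$.

(c) $\langle g,\dot\rho\rangle\ge\Omega(1/p)\|g\|^2-O(\|\phi\|^2)$.

*Proof.* Differentiating (4) and the definition of $\rho$ gives
$$\dot Y=K\dot Z+g,\qquad\dot Y'=\dot Y-\dot\rho,\qquad\dot Z'=\dot Z+\dot\rho-\dot\Sigma\rho.\tag{17}$$
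By (16), $\|\dot\Sigma\rho\|\le2\eta\|g_C\|$.

Let $g_C^\circ$ be $g_C$ with block $C$ set to zero, so that $\dot Y^\circ=K\dot Z^\circ+g^\circ$. The derivative of (3) is then the same linear system as (3), with $\mathbf g^\circ$ in place of $\mathbf he^\top$. Therefore
$$\dot{\mathbf Z}^\circ=E\dot Z_H'-G\mathbf g^\circ,\qquad\dot Y_H'=S\dot Z_H'+E^*\mathbf g^\circ.\tag{18}$$
In block $C$, the matrices $\dot Z_C$ and $\dot Y_C$ equal, respectively,
$$\dot\beta_CI-\tfrac12\beta_C\dot K\qquad\text{and}\qquad\dot\beta_CI+\tfrac12\beta_C\dot K+O(\eta\nu_C).\tag{19}$$

(a) By (17), $\|\dot Y'+\dot Z'\|=O(\|\dot Z\|+\|g_C\|)$.

At a leaf, convexity gives $\langle\dot Y',\dot Z'\rangle\ge0$, so the same bound holds for $\dot Y'$ and $\dot Z'$ separately.

At an internal port, $\dot Y'+\dot Z'=(S+I)\dot Z'+E^*\mathbf g^\circ$. By Lemma 6 and (18),
$$\|\dot Z_H'\|+\|\dot Y_H'\|+\|\dot{\mathbf Z}^\circ\|=O(\|\dot Z_H\|+\|g_H\|+\|\mathbf g\|).\tag{20}$$
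By (19), $\|\dot Z_C\|\le\|\dot Z_C^\circ\|+\phi_C+\|g_C\|$. Sum the squares over each depth and proceed downward through the constant number of depths.

(b) The two matrices are the values that $\dot\rho_H$ and $\dot{\hat Z}{}^\circ_C$ would take if $Z_H$ were held constant. The derivation of (20) applies with $\dot Z_H=0$.

(c) By (17) and $K=I+O(\eta)$, every port satisfies
$$\begin{aligned}\langle\dot Y',\dot Z'\rangle&=\langle\dot Y-\dot\rho,\dot Z+\dot\rho\rangle+O(\eta\nu_C^2)\\&=\langle\dot Y,\dot Z\rangle+\langle g_C,\dot\rho_C\rangle-\|\dot\rho_C\|^2+O(\eta\nu_C^2).\end{aligned}$$
By (19), block $C$ contributes $\dot\beta_C^2q_C-\frac14\beta_C^2\|\dot K\|^2+O(\eta\nu_C^2)$ to $\langle\dot Y,\dot Z\rangle$. So
$$\langle\dot Y,\dot Z\rangle\le\langle\dot Y^\circ,\dot Z^\circ\rangle+\phi_C^2+O(\eta\nu_C^2).$$
By (3), $\langle\dot{\mathbf Y}^\circ,\dot{\mathbf Z}^\circ\rangle=\langle\dot Y_H',\dot Z_H'\rangle$ at every internal node.

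Now sum over all ports. The terms of the internal nodes cancel. With $\mathcal D=\sum_{\text{leaves}}\langle\dot Y_i',\dot Z_i'\rangle$, we get
$$\langle g,\dot\rho\rangle\ge\|\dot\rho\|^2+\mathcal D-\|\phi\|^2-O(\eta\|\nu\|^2).\tag{21}$$
By (7),
$$\sum_{\text{leaves}}\big(\|\dot Y_i'\|^2+\|\dot Z_i'\|^2\big)=O(p\mathcal D).$$

By (17), $g_C=\dot Y'-\dot Z'+2\dot\rho+O(\eta\nu_C)$. At an internal port, (18) gives $\|\dot Y'-\dot Z'\|\le2\|\mathbf g\|+O(\eta\nu_C)$. Summing squares and proceeding upward,
$$\|g\|^2=O\big(\|\dot\rho\|^2+p\mathcal D+\eta^2\|\nu\|^2\big).$$
Combine this with (21) and (a). Since $\eta=p^{-2}$, the error $O(\eta)\|g\|^2$ is absorbed by the term $\Omega(1/p)\|g\|^2$. ∎

### 4.3 A local control rule

Define
$$X_C=\frac{B_C^\top\rho_C}{\eta\theta_C},\qquad\Psi(X)=(XX^\top)^pX,\qquad g_C^*=-\frac{\beta^2}{\theta_C}\Psi(X_C).$$

**Lemma 9.** Suppose that up to time $t$ the state is good and every port satisfies
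$$\|g_C-g_C^*\|\le\eta(\|g_C^*\|+\phi_C).\tag{22}$$
Then $\|\rho_C\|_{\rm op}\le\frac32\eta\theta_C$ at time $t$. Moreover, the lengths $\ell_C=\int_0^t\nu_C/\beta$ satisfy
$$\sum_C\ell_C^2=\tilde O(W).\tag{23}$$

*Proof.* Let
$$\Phi=\frac1{2p+2}\sum_C\mathrm{tr}\,(X_CX_C^\top)^{p+1}.$$
Then $\Phi(0)=0$, and the gradient of $\Phi$ in $X_C$ is $\Psi(X_C)$. By (16),
$$\eta\theta\dot X=\dot\rho-\tfrac12\dot K^\top\rho-(\dot\theta/\theta)\rho=\dot\rho+O(\eta\nu_C).$$
Using (22) and Lemma 8,
$$\eta\beta^2\dot\Phi=-\langle g,\dot\rho\rangle+O(\eta\|\nu\|^2)\le-\Omega(1/p)\|g\|^2+O(W\beta^2).$$
Divide by $\beta^2$ and integrate:
$$\eta\Phi(t)+\Omega(1/p)\int_0^t\|g\|^2/\beta^2\le O(pW).$$
Hence $\|X_C\|_{\rm op}^{2p+2}\le W^2$, which gives $\|X_C\|_{\rm op}\le2^{1/3}<3/2$. Lemma 8(a) and Cauchy–Schwarz in time give (23). ∎

By (15) and (23), the matrices $Z_C$ and $Y_C$ stay bounded by $W^{O(1)}$. Hence so do $h_C=(Y_C-K_CZ_C)e$, $M_C$ and $M_C^{-1}$, the last by (12). The same holds for $J_H^\partial$, by (15) and its choice at time $0$.

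## 5. The algorithm

It remains to achieve (22) in total time $\tilde O(d^2W)$.

### 5.1 Stored data and events

Put $\epsilon_0=p^{-L-7}$ and $\epsilon_C=p^{\mathrm{depth}(C)}\epsilon_0\le p^{-7}$.

Each port stores its report, as a linear function of time, and piecewise constant approximations $\tilde\Sigma,\tilde M,\tilde\Delta,\tilde\theta,\tilde\beta$. They are exact at time $0$. The report moves with velocity
$$\dot{\hat K}=-\frac{\tilde\beta^2}{\tilde\theta\,(\eta\tilde\theta)^{2p+1}}\,\mathcal U,\qquad\mathcal U=(\tilde\Delta\tilde M\tilde\Delta^\top\tilde\Sigma^{-1})^p\tilde\Delta.\tag{24}$$

For the analysis, write $M=QQ^\top$ with $\dot Q=\frac12\dot MM^{-1}Q$. Define the errors
$$\Gamma^\Sigma=B^\top(\Sigma-\tilde\Sigma)B,\qquad\Gamma^M=Q^{-1}(M-\tilde M)Q^{-\top},\qquad\Gamma^\Delta=\theta^{-1}B^\top(\Delta-\tilde\Delta)Q.$$
The *tracked* matrices are $\tilde\Sigma$ and $\tilde M$ at every port, and $\tilde\Delta$ at internal ports.

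**Invariant (I).** The state is good, and every tracked matrix at $C$ has $\|\Gamma\|_{\rm op}\le3\epsilon_C$.

The subroutine Correct, given in §5.2, tests a tracked matrix and changes it if needed. It always leaves the error at most $2\epsilon_C$.

**Refresh($H$).**

1. If $H$ is a port:
   - Correct $\tilde\Sigma_H$ and set $\tilde\beta=\beta$.
   - If $H$ is internal, correct $\tilde\Delta_H$ and set $\tilde\theta=\beta_H$.
   - If $H$ is a leaf, estimate $\zeta$ by $\tilde M_{01}/\tilde M_{00}$ and $zz^\top$ by $\tilde M_{11}-\tilde M_{01}^2/\tilde M_{00}$. Compute $\tilde\theta$ and $\tilde\Delta$ from these estimates and the current report, using (10).
   - Reset the velocity by (24).
2. For each port $C$ that is a child of $H$, correct $\tilde M_C$. If it changed, call Refresh($C$).

Let $\tilde g_C^2=\mathrm{tr}(\tilde\Sigma^{-1}\dot{\hat K}\tilde M\dot{\hat K}{}^\top)$. Under (I), $\tilde g_C$ is within a factor $2$ of $\|g_C\|$. Each node has a clock, reset at each of its refreshes, that runs at rate
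$$1+n_H^{-(\gamma-1)/2}\sum_{C\sim H}\tilde g_C/\tilde\beta_C.\tag{25}$$
Here $\tilde\beta_C$ is the copy of $\beta$ stored at $C$. When the clock reaches $\epsilon_0$, we call Refresh($H$). The rates are piecewise constant, so a priority queue finds the next event. At the end of the schedule we apply Lemma 7.

### 5.2 The subroutine Correct

Assume that (I) and (22) have held so far. Each error has the form $\Gamma=P_1(N-\tilde N)P_2$, where $N$ is $\Sigma$, $M$ or $\Delta$. Write $\epsilon=\epsilon_C$ and $k=\lceil\sqrt{q_C}\rceil$.

**Auxiliary matrices.** We keep the following explicitly:

- square factors of $\tilde\Sigma$ and $\tilde M$, and their inverses;
- the matrices $\mathcal U$ and $\tilde\Sigma^{-1}\mathcal U\tilde M\mathcal U^\top$;
- at each internal node, $(J^{F\top}\tilde{\boldsymbol\Sigma}J^F)^{-1}$.

After a change of rank $O(k)$ to a tracked matrix at $C$, all of these can be updated in $\tilde O(\bar n_C^{\gamma-1/2})$ time. For inverses, use the Woodbury identity. For products, change one factor at a time.

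For a factor $\mathcal F$, write the new matrix as $\mathcal F(I+UN_0U^\top)\mathcal F^\top$, where $U$ has $O(k)$ orthonormal columns. If $L_0L_0^\top=I+N_0$, then $\mathcal F(I+U(L_0-I)U^\top)$ is a new factor.

**Access to the target.** We can multiply by a matrix $N^\#$, and by its transpose, where
$$\|P_1(N^\#-N)P_2\|_{\rm op}=O(\epsilon/p).$$
For $\Sigma$, use the current report. For $\Delta$, use (9). For $M_C$, use (11) with $\tilde M_H$ in place of $M_H$. Congruence preserves spectral approximation, so this substitution causes relative error $O(\epsilon_H)=O(\epsilon_C/p)$.

These formulas contain the inverses of $J^{F\top}\mathbf KJ^F$, $S+\Sigma$ and $\Sigma$. Precondition them by $J^{F\top}\tilde{\boldsymbol\Sigma}J^F$, $2\tilde\Sigma$ and $\tilde\Sigma$, respectively. By Lemma 6 and (I), the preconditioned matrices are $I+O(\eta)$. Truncate their Neumann series after $O(\log W)$ terms. By the polynomial bounds after Lemma 9, the added error is at most $1/W$.

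The stored factors give matrices $\tilde P_1,\tilde P_2$ that agree with $P_1,P_2$ up to orthogonal factors and factors $I+O(\epsilon)$. We freeze them during the call and work with
$$F=\tilde P_1(N^\#-\tilde N)\tilde P_2.$$
After absorbing the orthogonal factors into $\Gamma$, we have $\|F-\Gamma\|_{\rm op}=O(\epsilon/p)$.

Within Refresh($H$), multiplying $F$ by one vector costs $\tilde O(n_H^2)$. Multiplying it by $k$ vectors costs $\tilde O(\bar n_C^{\gamma-1/2})$.

We use a standard form of randomized subspace iteration (see [HMT]).

**Lemma 10.** Let $\Omega$ be a fresh Gaussian matrix with $k$ columns. Let $\Pi$ be the orthogonal projection onto the range of $(FF^\top)^j\Omega$, for a sufficiently large $j=O(\log W)$. With high probability,
$$\|(I-\Pi)F\|_{\rm op}^2\le2\sigma_k(F)^2,\qquad\|\Pi F\|^2\ge k\,\sigma_k(F)^2/2.$$

*Proof.* If $F$ has rank below $k$, then $\Pi F=F$ almost surely. Otherwise let $U_1$ hold the top $k$ left singular vectors, and put $\Omega_1=U_1^\top\Omega$ and $A_0=FF^\top$. With high probability $\kappa=\|\Omega\|_{\rm op}\|\Omega_1^{-1}\|_{\rm op}\le W^{O(1)}$. Choose $j$ so that $(1+\kappa)^{1/j}\le2$.

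For a unit vector $v$ orthogonal to the range, Jensen's inequality gives
$$(v^\top A_0v)^j\le v^\top A_0^jv=v^\top A_0^j(I-\Omega\Omega_1^{-1}U_1^\top)v\le(1+\kappa)\sigma_k^{2j}.$$
The last step uses $U_1^\top(I-\Omega\Omega_1^{-1}U_1^\top)=0$. This proves the first bound.

Every $y=A_0^j\Omega a$ satisfies $\|y\|\ge\sigma_k^{2j}\|\Omega a\|/\kappa$. The moments $(\Omega a)^\top A_0^i(\Omega a)$ are log-convex in $i$, so
$$y^\top A_0y/\|y\|^2\ge(\|y\|/\|\Omega a\|)^{1/j}\ge\sigma_k^2/2.$$
Sum over an orthonormal basis of the range. ∎

**Correct.**

1. *Test.* Apply Lemma 10 with a single column. If $\|\Pi F\|\le\epsilon/2$, return.
2. *Rounds.* Apply Lemma 10 with $k$ columns and add $\tilde P_1^{-1}\Pi F\tilde P_2^{-1}$ to $\tilde N$. This replaces $F$ by $(I-\Pi)F$. Repeat, stopping after the first round in which $\|\Pi F\|\le\sqrt k\,\epsilon/40$.
3. If $N$ is $\Sigma$ or $M$, symmetrize $\tilde N$ by symmetrizing each round's increment. Update the auxiliary matrices one increment at a time.

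A passed test implies $\|F\|_{\rm op}\le\epsilon$, so $\|\Gamma\|_{\rm op}\le2\epsilon$. A failed test implies $\|\Gamma\|_{\rm op}\ge\epsilon/3$. After the last round, Lemma 10 gives $\|F\|_{\rm op}\le\epsilon/20$, so $\|\Gamma\|_{\rm op}\le\epsilon/10$.

Symmetrization increases neither norm of $\Gamma$. The norm $\|F\|_{\rm op}$ never increases during a call, so all intermediate errors are $O(\epsilon)$. In particular, the intermediate symmetrized matrices are positive definite.

**Lemma 11.** The total number of rounds at port $C$ is $\tilde O(\ell_C/w_C)$.

*Proof.* We first show that, between corrections,
$$\|\dot\Gamma\|=O(\nu_C/\theta_C).\tag{26}$$
Changes of $B$, $\Sigma$ and $\theta$ are covered by (16).

For $M$, note that $Q^{-1}\hat Z$ has orthonormal rows. The lower right block of $M^{-1}$ is $(zz^\top)^{-1}\preceq\theta^{-2}I$. Thus
$$2\|Q^{-1}\dot Q\|=\|Q^{-1}\dot MQ^{-\top}\|\le2\|\dot Z\|/\theta.$$
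For $\Delta$, we have $\|\dot\Delta Q\|=\|\dot\rho-\Delta_1\dot Z\|=O(\nu_C)$. This proves (26). By (12), the total continuous movement of $\Gamma$ is $O(\ell_C/w_C)$.

Before each failed test, $\|\Gamma\|_{\rm op}$ must grow from at most $\epsilon/10$ to at least $\epsilon/3$. This bounds the number of rounds that end a call.

Every other round has $\|\Pi F\|^2>k\epsilon^2/1600$. It subtracts from $\Gamma$ a matrix $C_0$ that is within $O(k\epsilon^2)$ of $\Pi F$ in nuclear norm. Since $\|\Gamma-F\|_{\rm op}=O(\epsilon/p)$, the decrease in $\|\Gamma\|^2$ is
$$2\langle\Gamma,C_0\rangle-\|C_0\|^2=\|\Pi F\|^2-O(k\epsilon^2/p)=\Omega(k\epsilon^2).$$
On the other hand, (I) gives $\|\Gamma\|=O(\sqrt{q_C})=O(k)$. By (26), the total increase of $\|\Gamma\|^2$ is $O(k\ell_C/w_C)$. Initially $\Gamma=0$, and $1/\epsilon$ is polylogarithmic, so the lemma follows. ∎

### 5.3 Correctness

Assume that (I) has held so far. We show that (22) holds and that (I) holds with room to spare.

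**Drift between refreshes.** Consider an interval between two refreshes of $H$. The matrix $\tilde M_H$ is constant on it, so $M_H$ varies by a factor $1+O(\epsilon_H)$. By (25), the interval has length at most $\epsilon_0$, and
$$\int\sum_{C'\sim H}\|g_{C'}\|=O(\epsilon_0\beta w_C)\qquad\text{for every }C\sim H.\tag{27}$$
So each of these $\Sigma_C$ and $\beta_C$ varies by a factor $1+O(\epsilon_0)$.

For internal $H$, Lemma 8(b) and (27) show that $\Delta_H\tilde M_H^{1/2}$ moves by $O(\epsilon_0\theta_H)$. They also show that $\mathcal E_C\tilde M_H^{1/2}$ moves by $O(\epsilon_0\beta w_C)$, while its first row is constant. The lower right block of $M_C^{-1}$ is at most $(\beta w_C)^{-2}I$. Hence, by (11), $M_C$ varies by a factor $1+O(\epsilon_H)=1+O(\epsilon_C/p)$.

Every error tested in Refresh($H$) is at most $2\epsilon_C$ at the start of the interval. It therefore stays below $2\epsilon_C+O(\epsilon_C/p)<\frac52\epsilon_C$.

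**Leaves.** We claim that $\|\Gamma^\Delta\|=O(\epsilon_i)$ at a leaf as well.

Let $\hat K_0=[h_0\ K_0]$ be the report at the last refresh. Let $\tilde Z$ have the estimated values of $\zeta$ and $\|z\|$, with $\tilde z$ a positive multiple of the current $z$. By (I), $\|\tilde Z-Z\|=O(\epsilon_i\theta)$. To see this, apply the triangular congruence that takes $M$ to the identity. In particular $\tilde\theta=(1+O(\epsilon_i))\theta$.

Let $\tilde Y,\tilde Z',\tilde Y'$ solve the leaf equations for $\hat K_0$ and $\tilde Z$. By (27), $\|\tilde Y-Y\|=O(\epsilon_i\theta)$. We have
$$Y'+K_0Z'=Y+K_0Z+(K_0-K)(Z'-Z),\qquad\tilde Y'+K_0\tilde Z'=\tilde Y+K_0\tilde Z.$$
The right sides differ by $O(\epsilon_i\theta)$. Convexity gives $\langle Y'-\tilde Y',Z'-\tilde Z'\rangle\ge0$. So both $Y'-\tilde Y'$ and $Z'-\tilde Z'$ are $O(\epsilon_i\theta)$, and the two residuals differ by $O(\epsilon_i\theta)$.

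The second entry of $\tilde\Delta$ is $O(1)$. It follows that $\|(\tilde\Delta-\Delta)\hat Z\|=O(\epsilon_i\theta)$, as claimed.

This comparison also shows that the root of (10) for the estimated data lies in $[1/64,64]$. All quantities involved are bounded by $W^{O(1)}$, so $O(\log W)$ bisection steps give sufficient accuracy.

**Accuracy of the control.** At every port we now have:

- $\|\tilde\Delta\hat Z/(\eta\theta)-X\|_{\rm op}=O(\epsilon_C/\eta)$;
- $\tilde M=\hat Z(I+O(\epsilon_C))\hat Z^\top$ and $\tilde\Sigma^{-1}=I+O(\epsilon_C)$;
- $\tilde\theta/\theta$ and $\tilde\beta/\beta$ are $1+O(\epsilon_C)$.

Thus (24) gives
$$g_C=-\frac{\beta^2}{\theta}\,X_1X_2^\top X_3\cdots X_{2p+1},\qquad\|X_j-X\|_{\rm op}\le\epsilon'=O(p^{-5}).$$
Replace the factors by $X$ one at a time. Bound each difference using Hölder's inequality for the Schatten $4p$-norm and Weyl's inequality. The product then differs from $\Psi(X)$ by at most
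$$(2p+1)\,\epsilon'\Big(\sum_{j\le q_C}(\sigma_j(X)+\epsilon')^{4p}\Big)^{1/2}=O(p^{-4})\big(\|\Psi(X)\|+\sqrt{q_C}\big).$$
Since $\beta^2\sqrt{q_C}/\theta_C\le\phi_C$, this proves (22).

**Conclusion.** Up to any time through which (I) has held, Lemma 9, (15) and the drift estimate show that all inequalities in (I) hold with a fixed margin. By (15), each $\Sigma_C$ stays uniformly positive definite. The number of events so far is bounded, as counted below. By continuity, (I) holds for the whole schedule. A union bound covers all uses of Lemma 10, each of which draws fresh randomness.

At the end, $\beta=2$ and $\lambda=0$. So $\theta_i\ge2$, and (2) and (14) give $\sum\theta_i^2\le(1+O(\eta))8W$. Lemma 7 then returns the vectors required by Proposition 5.

### 5.4 Running time

Apart from its rounds, Refresh($H$) costs $\tilde O(dn_H^2)\le\tilde O(dn_H^{\gamma-1/2})$. By (25), the clock of $H$ causes
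$$\tilde O\Big(1+n_H^{-(\gamma-1)/2}\sum_{C\sim H}\ell_C\Big)$$
refreshes. Every other refresh of $H$ follows a round on $\tilde M_H$, and we charge it to that round.

A round at $C$, including this charge, costs $\tilde O(d\bar n_C^{\gamma-1/2})$. By Lemma 11 there are $\tilde O(\ell_C\,\bar n_C^{-(\gamma-1)/2})$ such rounds.

The total time, including initialization and rounding, is therefore
$$\tilde O\Big(dW+d\sum_C\bar n_C^{\gamma/2}\ell_C\Big)\le\tilde O\Big(dW+d\Big(\sum_C\bar n_C^\gamma\Big)^{1/2}\Big(\sum_C\ell_C^2\Big)^{1/2}\Big)=\tilde O(d^2W),$$
by (2) and (23). This proves Proposition 5, and with it Theorems 1–3. ∎
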